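# Connected topological manifolds have no compact quantum symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goswami proved that a compact quantum group acting faithfully and smoothly on a compact connected smooth manifold is classical. We remove all smoothness assumptions, and also compactness of the manifold: a compact quantum group acting faithfully on a connected topological manifold is a compact Lie group. We also show that a compact quantum group acting faithfully and ergodically on a connected compact Hausdorff space is classical, which answers a question of Huang.

## 1. Introduction

An *action* of a compact quantum group $(Q,\Delta)$ on a compact Hausdorff space $X$ is a coassociative unital $*$-homomorphism $\alpha:C(X)\to C(X)\otimes Q$ such that $\alpha(C(X))(1\otimes Q)$ has dense span. Write $\alpha_x(f)=\alpha(f)(x)\in Q$. The action is *faithful* if these elements generate $Q$, and *ergodic* if every invariant function is constant. Actions on locally compact spaces are defined using $C_0(X)$, and they extend to the one-point compactification. Manifolds are Hausdorff and second countable, and have no boundary unless stated otherwise.

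### Previous results

Goswami [G], building on Goswami–Joardar [GJ], proved that $Q$ is commutative if it acts faithfully and smoothly on a compact connected smooth manifold $M$. The strongest extension I know is due to Chirvasitu and Goswami [CG]. They weaken smoothness to $\alpha(C^\infty(M))\subset C^\infty(M,Q)$, and they treat actions preserving the geodesic distance of a compact connected Riemannian manifold, possibly with boundary.

For merely continuous actions, Huang [H1] constructed faithful actions of quantum permutation groups on connected spaces that are not manifolds. He asked whether a noncommutative $Q$ can act faithfully and *ergodically* on a connected compact space. Freslon, Taipe and Wang [FTW1, FTW2] excluded this for quantum permutation groups and other free easy quantum groups.

### New results

**Theorem A.** *Let $M$ be a connected topological manifold, compact or not, with or without boundary. If a compact quantum group $Q$ acts faithfully on $M$, then $Q\cong C(G)$ for a compact Lie group $G$.*

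This follows by applying the next theorem to the interior of $M$, viewed inside $M$ if $M$ is compact and inside the one-point compactification otherwise.

**Theorem B.** *Let $Q$ act on a compact metrizable space $X$. Let $M\subset X$ be a connected open subset which is a topological manifold; it need not be invariant. Then the elements $\alpha_x(f)$, for $x\in\overline M$ and $f\in C(X)$, commute with one another. If $M$ is dense and the action is faithful, then $Q\cong C(G)$ for a compact Lie group $G$.*

Theorem B also covers, for example, all irreducible complex projective varieties, however singular. Connectedness of $M$ cannot be replaced by connectedness of $X$: the quantum group $C^*(\mathbb Z/2*\mathbb Z/2)$ acts faithfully on a figure eight, each generator reflecting one loop.

**Theorem C.** *If $Q$ acts faithfully and ergodically on a connected compact Hausdorff space, then $Q$ is commutative.*

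### Method and credit

Sections 2–4 show that orbits of arbitrary actions are inverse limits of smooth manifolds, and prove a slice theorem. Section 5 proves a finiteness theorem for certain maps from manifolds. Section 6 combines these to prove a principal orbit theorem, which gives Theorem B.

For commutative $Q$, Theorem A is the compact case of the Hilbert–Smith conjecture, proved in a recent preprint of OpenAI [O]. I use no result of [O], but Section 5 takes two ideas from it. One is to attach signatures to summands of a direct image sheaf. The other is to use Serre's theorem on odd spheres to move a test map into a small open set.

The argument of [O] uses Witt groups and the characters of $\mathbb Z_p$. Here no group is available, and the signatures are used instead to show that ranks of sheaves are generically constant. They are constructed as twisted Novikov signatures along products of surfaces, a device from Gromov's proof of the topological invariance of rational Pontryagin classes [Gr]. The strategy of proving commutativity of derivatives of all orders, used in Section 3, comes from [GJ, G].

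## 2. Orbits

We use the basic theory of actions from [P, DC]. Let $h$ be the Haar state and $Q_0\subset Q$ the dense Hopf $*$-algebra. The finite-dimensional $Q_0$-comodules in $C(X)$ span a dense $*$-subalgebra $A$. The map $(\mathrm{id}\otimes h)\alpha$ is a conditional expectation onto the algebra $C(Y)$ of invariant functions.

Let $p:X\to Y$ be the corresponding quotient map. Its fibres are the *orbits*, and a union of orbits is called *saturated*. An orbit $O$ carries the invariant probability measure $\mu_O(f)=h(\alpha_x f)$, which is independent of $x\in O$.

**Lemma 2.1.** *The support of $\mu_O$ is $O$.*

*Proof.* Let $F\subset A$ be a finite-dimensional comodule. Choose a basis with $\alpha(f_j)=\sum_i f_i\otimes u_{ij}$ and $u$ unitary. By invariance, the Gram matrix $(\mu_O(\bar f_if_j))$ commutes with $u$. After a unitary change of basis it is diagonal, and $u$ is block diagonal according to its eigenvalues.

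For a block $J$ with eigenvalue $c$, the function $\sum_{j\in J}|f_j|^2$ is invariant, so it equals $c|J|$ on $O$. Cauchy–Schwarz gives
$$\sup_O|f|\le(\dim F)^{1/2}\|f\|_{L^2(\mu_O)}\qquad(f\in F).$$
Since $A$ is commutative, $f^m$ lies in a comodule of dimension at most $(m+1)^{\dim F}$. Apply the inequality to $f^m$ and take $m$-th roots. This gives $\sup_O|f|\le\|f\|_{L^\infty(\mu_O)}$ on $A$, hence on $C(X)$. ∎

Consequently, a finite sum of the measures $\mu_O$ defines an invariant inner product on any given finite-dimensional $*$-closed comodule. In a real orthonormal basis, its corepresentation $v$ is *orthogonal*: it is unitary and has self-adjoint entries. The entries of these matrices generate a Hopf $*$-algebra with involutive antipode, on which $h$ is therefore a trace (compare [H2]).

Replace $Q$ by the closure of this Hopf algebra in the reduced version of $Q$. Since $Q_0$ embeds in the reduced version, this does not change the commutation relations among the $\alpha_x(f)$, $f\in A$. **From now on, $h$ is a faithful trace.** By Lemma 2.1, for $x\in O$ the map $\alpha_x$ descends to an embedding $C(O)\to Q$. Thus $Q$ acts ergodically on each orbit.

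A continuous map $r$ between $Q$-spaces, or between saturated subsets of them, is *equivariant* if $\alpha_x(f\circ r)=\alpha_{r(x)}(f)$. An equivariant map between ergodic spaces preserves the invariant measures, so it is onto.

For orthogonal $v$, a continuous map $\varphi$ into row vectors $\mathbb R^\nu$ is *$v$-equivariant*, or simply equivariant, if
$$\alpha_x(\varphi)=\varphi(x)v.$$
Such maps separate the points of $X$, and a pair of them is equivariant for the direct sum. On an orbit $|\varphi|$ is constant, so the $v$-equivariant maps on an orbit form a vector space of dimension at most $\nu$.

Every $v$-equivariant map $\psi$ on an orbit extends to one on $X$. Indeed, take a continuous extension $\tilde\psi$ and put
$$\varphi_j(x)=\sum_i h\big(\alpha_x(\tilde\psi_i)v_{ji}\big).$$
This is real and extends $\psi$. It is equivariant by invariance of $h$ and the identity $1\otimes v_{ji}=\sum_l\Delta(v_{li})(v_{lj}\otimes1)$.

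A **model** is the image $Z\subset\mathbb R^\nu$ of an orbit under a $v$-equivariant map. It is an ergodic $Q$-space. For $z\in Z$, the tuple $zv$ consists of commuting self-adjoint elements with joint spectrum $Z$, and $\alpha_z(f)=f(zv)$. We will repeatedly use
$$\sum_j(\xi v)_j(\eta v)_j=\langle \xi,\eta\rangle1\qquad(\xi,\eta\in\mathbb R^\nu).\tag{1}$$

## 3. Models are manifolds

**Proposition 3.1.** *A model $Z$ is a compact real analytic submanifold of pure dimension, and its invariant measure $\mu$ is normalized Riemannian volume. For each component $K$ of $Z$, the algebras $\alpha_z(C(Z))$, $z\in K$, generate a commutative $C^*$-algebra $Q_K$.*

*Proof.* Let $I$ be the ideal of real polynomials vanishing on $Z$. Its real zero set $\tilde Z$ lies in a sphere, so it is compact. For $z\in\tilde Z$ put
$$T_z=\{\xi:df_z(\xi)=0\text{ for all }f\in I\}.$$
A $Q$-valued polynomial vanishing on $Z$ vanishes on $\tilde Z$, and its derivative at $z$ vanishes on $T_z$. In particular, for every $z\in\tilde Z$ the tuple $zv$ commutes, and $h(f(zv))=\mu(f)$ for all polynomials $f$. Since $h$ is faithful, the joint spectrum of $zv$ is $Z$.

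*Step 1: first derivatives.* Let $z\in\tilde Z$ and $\xi\in T_z$, and put $a=zv$, $b=\xi v$. The operators $\delta_i=[a_i,\cdot\,]$ commute and are symmetric for the inner product $h(x^*y)$. Differentiating $[a_i,a_j]=0$ gives $\delta_ib_j=\delta_jb_i$, and (1) gives $\sum_i\delta_ib_i=0$. Hence
$$\sum_i\delta_i^2b_j=\delta_j\sum_i\delta_ib_i=0.$$
Taking the inner product with $b_j$ shows that $[a_i,b_j]=0$ for all $i,j$.

*Step 2: smoothness.* For $f\in I$, differentiate $f(zv)=0$ along $\xi$, with any fixed ordering of the monomials. By Step 1,
$$\sum_j(\xi v)_j(\partial_jf)(zv)=0.$$
Choose generators $f_l$ of $I$ and put $\Gamma_{jk}=\sum_l\partial_jf_l\,\partial_kf_l$. Then $\Gamma(z)\ge0$ has kernel $T_z$. If $\Pi$ is the orthogonal projection onto $T_z$, we have shown that $\Pi v\,\Gamma(zv)=0$. Therefore
$$v^*\Pi v\le(1+s\Gamma(zv))^{-1}\qquad(s>0).$$
Apply $\mathrm{Tr}\otimes h$ and let $s\to\infty$:
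$$\dim T_z\le\int_Z\dim T_{z'}\,d\mu(z').$$
So the maximum $k$ of $\dim T_z$ on $\tilde Z$ is attained $\mu$-almost everywhere. The set where it is attained is Zariski closed, so it is all of $\tilde Z$.

Looking at generic points, we see that every irreducible component of $\tilde Z$ has dimension $k$. Thus every point is nonsingular, and $\tilde Z$ is an analytic $k$-dimensional submanifold [BCR, §3.3].

*Step 3: commutativity.* Let $\gamma$ be an analytic arc in $\tilde Z$ and put $a(t)=\gamma(t)v$. We claim that $[a_i(t),a_j^{(m)}(t)]=0$ for all $i,j,m,t$. This is known for $m\le1$. If it holds up to $m\ge1$, differentiation gives
$$[a_i,a_j^{(m+1)}]=-[a_i',a_j^{(m)}].$$
The right side commutes with $a_i$. Hence $\delta_i^2a_j^{(m+1)}=0$, and symmetry of $\delta_i$ gives $\delta_ia_j^{(m+1)}=0$.

By analyticity, $[a_i(t),a_j(s)]=0$ for all $s,t$. Any two points in a connected component $K$ of $\tilde Z$ are joined by a geodesic, which is analytic. So the entries of $zv$, $z\in K$, generate a commutative unital $C^*$-algebra $Q_K$.

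*Step 4: homogeneity.* Extend a character of $Q_K$ to a state $\chi$ of $Q$, and let $g=(\chi(v_{ij}))$. Then $z\mapsto zg$ sends $K$ into the joint spectrum $Z$, and it is isometric on the linear span of $K$ by (1). So $Kg$ is a connected component of $\tilde Z$.

Given $z\in K$ and $z'\in Z$, we can arrange $zg=z'$, by extending to $Q_K$ the character of $C^*(1,zv)$ given by $z'$. Hence $Z$ is a union of connected components of $\tilde Z$.

For $K\subset Z$ and $f\ge0$, invariance gives
$$\mu(f)=\int_Z\chi(\alpha_zf)\,d\mu(z)\ge\int_Kf(zg)\,d\mu(z).$$
Since $K$ and $Kg$ can be any two components of $Z$, all components have equal mass. It follows that every such $g$ carries $\mu|_K$ to $\mu|_{Kg}$. Thus $\mu|_K$ is invariant under a transitive compact group of isometries, and $\mu$ is normalized volume. ∎

**Proof of Theorem C.** The space $X$ is a single orbit. Any two elements of $A$ are linear combinations of the coordinates of one equivariant map $\varphi$. The model $\varphi(X)$ is connected, so Proposition 3.1 shows that all $\alpha_x(f)$, $x\in X$, $f\in A$, commute. These elements generate the given quantum group. ∎

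**Proposition 3.2.** *An equivariant map $\pi:Z'\to Z$ between models is a smooth surjective submersion, hence a fibre bundle. If the dimensions agree, it is a covering of constant degree, and averaging over its fibres intertwines the coactions.*

*Proof.* Suppose first that $Z'$ is a model for $v\oplus v'$ and $\pi$ is the first coordinate projection. Step 4 supplies maps $\chi(v)\oplus\chi(v')$ carrying any point of a component $K'$ of $Z'$ to any point of $Z'$. They are isometric on the span of $K'$, and $\chi(v)$ is isometric on the span of $\pi K'$, again by (1). So the singular values of $d\pi$ are constant on $Z'$. Since $\pi$ is onto, Sard's theorem shows that it is a submersion.

In general, apply this to both projections of the graph of $\pi$, which is a model. The projection to $Z'$ is a bijective submersion, hence a diffeomorphism.

If the dimensions agree, $\pi$ is thus a covering with constant Jacobian. It preserves normalized volume, so its degree is constant. Fibre averaging is then the $L^2$-adjoint of $\pi^*$. The latter intertwines the unitary corepresentations on the $L^2$-spaces, and so does its adjoint. ∎

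**Corollary 3.3.** *An equivariant map $r$ from an orbit $O$ to a model $Z$ is injective if one of its fibres is a single point.*

*Proof.* If $r$ identifies two points, separate them by an equivariant $\varphi$. Then $(r,\varphi)(O)\to Z$ is not injective. By Proposition 3.2, all its fibres have at least two points, and so do those of $r$. ∎

## 4. Slices

From now on $X$ is metrizable. A **slice** is an equivariant map $r:T\to Z$ from a saturated open subset of $X$ to a model. The constant map on $X$ is an example. A slice determines a proper surjection
$$q=(p,r):T\to p(T)\times Z.$$

**Lemma 4.1.** *Let $r:T\to Z$ be a slice, $O\subset T$ an orbit, and $\varphi:O\to\mathbb R^\nu$ equivariant. Put $Z'=(r,\varphi)(O)$, with projection $\pi:Z'\to Z$. Then $(r,\varphi)$ extends to a slice $r':T'\to Z'$ with $O\subset T'\subset T$ and $\pi r'=r$.*

We call $r'$ a *refinement* of $r$. Taking $r$ constant shows that every equivariant map from an orbit to a model extends to a slice.

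*Proof.* Extend $\varphi$ equivariantly to $X$ and put $\psi=(r,\varphi)$. As $\pi$ is a submersion, $Z'$ has a fibrewise tubular neighbourhood in $Z\times\mathbb R^\nu$. Each point $(z,a)$ of it has a unique nearest point $\rho(z,a)$ in $\pi^{-1}(z)$, and $\rho$ is continuous. The union $T'$ of the orbits that $\psi$ maps into this neighbourhood is open. Put $r'=\rho\psi$. It remains to prove equivariance.

Fix an orbit $O_1\subset T'$, and let $d=|\psi-r'|$ on $O_1$. Take $x\in O_1$ and $z'=r'(x)$. Left and right multiplications commute on $L^2(Q,h)$, so
$$m(f\otimes g)=h\big(\alpha_x(f)\alpha_{z'}(g)\big)$$
defines a probability measure on $O_1\times Z'$, with first marginal $\mu_{O_1}$. For real $f,g$,
$$\int|f(x_1)-g(z_1)|^2\,dm(x_1,z_1)=\|\alpha_xf-\alpha_{z'}g\|_2^2.\tag{2}$$
By (1) and (2),
$$\int|r(x_1)-\pi z_1|^2\,dm=0,\qquad\int|\psi(x_1)-z_1|^2\,dm=d(x)^2.$$
The first identity implies $|\psi(x_1)-z_1|\ge d(x_1)$ almost everywhere. So $\int d^2\,d\mu_{O_1}\le d(x)^2$ for every $x\in O_1$, and $d$ is constant by Lemma 2.1.

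Uniqueness of nearest points now forces $z_1=r'(x_1)$ almost everywhere. By (2), $\alpha_x(g\circ r')=\alpha_{z'}(g)$. ∎

**Lemma 4.2.** *Let $r:T\to Z$ be a slice and $N$ a neighbourhood of $x\in T$. There are a refinement $r'$ defined at $x$ and an open set $V'\ni q'(x)$ with $q'^{-1}(V')\subset N$, where $q'=(p,r')$. Moreover, $q$ is open.*

*Proof.* By compactness, some equivariant $\varphi$ has $\varphi^{-1}(\varphi(x))$ inside the interior of $N$. Refine by $\varphi$ and use properness of $q'$. Then $q(N\cap T)$ contains the open neighbourhood $(\mathrm{id}\times\pi)(V')$ of $q(x)$. ∎

We now isolate the property of slices that the topological argument needs. Let $q:W\to V$ be a proper open surjection of locally compact metrizable spaces, with totally disconnected fibres. The stalks of $\mathcal H=q_*\mathbb R_W$ are the algebras of locally constant functions on the fibres.

**Definition.** Such a map is a **Peter–Weyl map** if there is a linear sheaf morphism $E:\mathcal H\to\mathbb R_V$ with the following properties.

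1. $E(1)=1$, and $(f,g)\mapsto E(fg)$ is positive definite on every stalk.
2. $\mathcal H$ is the union of a directed family of orthogonal summands with finite-dimensional stalks.

Here an *orthogonal summand* is a subsheaf with a complementary subsheaf that is orthogonal to it on every stalk. The constants $\mathbb R_V$ are one, with complement $\ker E$.

The property is preserved by restriction over a locally closed subset of $V$, and by taking the product with $\mathrm{id}_{\mathbb R^j}$. It is also preserved by restriction to an open and closed $W'\subset W$ that maps onto $V$. To see this, let $e=1_{W'}$ and use $E/E(e)$ on $e\mathcal H$. If $P$ is the projection onto a summand $\mathcal F$ with finite-dimensional stalks, then $ePe$ is positive and of finite rank on each stalk. Its image $e\mathcal F$ and its kernel split $e\mathcal H$ orthogonally.

For $y\in Y$, let $k(y)$ be the supremum of the dimensions of the models that are equivariant images of $p^{-1}(y)$. For a slice $r:T\to Z$ we have $k\ge\dim Z$ on $p(T)$. By Lemma 4.1, $k$ is therefore lower semicontinuous.

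**Proposition 4.3.** *For any slice, $q$ is a Peter–Weyl map over the closed subset $\{(y,z):k(y)=\dim Z\}$ of $p(T)\times Z$.*

*Proof.* Fix $(y,z)$ in this subset, and put $O=p^{-1}(y)$ and $F=q^{-1}(y,z)$. Call the models $Z'=(r,\varphi)(O)$ *levels*. They form a directed system of finite coverings $\pi:Z'\to Z$, with bonding maps of constant degree, and
$$F=\varprojlim\pi^{-1}(z).$$
Thus $F$ is totally disconnected, and each locally constant function on it comes from some level. Define $E$ on this stalk by averaging over $\pi^{-1}(z)$. This is independent of the level and satisfies property 1.

For orthogonal $v$, let $A_v(O)$ be the real span of the coordinates of all $v$-equivariant maps on $O$. It is finite-dimensional and comes from one level. Let $P_v$ be the orthogonal projection of the stalk onto $A_v(O)|_F$. The ranges of the $P_v$ are directed under direct sums of corepresentations. They exhaust the stalk, because polynomials on a level restrict to all functions on the finite set $\pi^{-1}(z)$.

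Similarly, let $P_v^{Z',z}$ be the orthogonal projection of $\mathbb R^{\pi^{-1}(z)}$ onto the restriction of $A_v(Z')$. Between two levels, pullback and fibre averaging preserve the spaces $A_v$, by Proposition 3.2, and they are adjoint on the fibres over $z$. Hence $P_v$ restricts to $P_v^{Z',z}$ on every level.

We claim that $P_v^{Z',z}$ is locally constant in $z$, in local trivializations of $\pi$. Choose an equivariant $\psi$ on $Z'$ whose coordinates span $A_v(Z')$. Then $P_v^{Z',z}$ is the range projection of the Gram matrix $(\langle\psi(a),\psi(b)\rangle)_{a,b\in\pi^{-1}(z)}$. For each $m\geq1$,
$$\sum_{a,b\in\pi^{-1}(z)}\langle\psi(a),\psi(b)\rangle^m=\Big|\sum_{a\in\pi^{-1}(z)}\psi(a)^{\otimes m}\Big|^2.$$
By Proposition 3.2, the vector on the right transforms under a unitary corepresentation, so its norm is constant on $Z$. Thus all power sums of the entries of the Gram matrix are constant. The entries therefore lie in a fixed finite set. Being continuous, they are locally constant, which proves the claim.

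Finally, extend a level $O\to Z'$ to a refinement $r'$. Every germ of $\mathcal H$ at $(y,z)$ is represented, for some level, by $f\circ r'$, where $f$ is locally constant on $\pi^{-1}(D)$ for a small disc $D\ni z$. On every nearby orbit with $k=\dim Z$, the map $r'$ again exhibits $Z'$ as a level. So $E$ and $P_v$ are computed on all nearby stalks by the same finite average and the same finite matrix. They are therefore sheaf morphisms. ∎

## 5. A finiteness theorem

This section involves no quantum groups. Cohomology is sheaf cohomology, with real coefficients unless indicated. We use Poincaré duality with local coefficients and the following standard facts (see [B]).

- A proper map with totally disconnected fibres has no higher direct images.
- Compactly supported cohomology commutes with directed unions of sheaves, and with extension of scalars along $\mathbb Z\subset\mathbb Q\subset\mathbb R$.
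- A proper closed subset of a connected $n$-manifold has $H_c^n=0$, over $\mathbb Z$ and over $\mathbb R$.
- With coefficients in a real local system of finite rank, restriction from a manifold to a compact subset has finite-dimensional image in cohomology.

For a Peter–Weyl map we have $H_c^*(W)=H_c^*(V;\mathcal H)$ and $E_*q^*=\mathrm{id}$. Hence
$$q^*:H_c^*(V)\to H_c^*(W)\quad\text{is injective.}\tag{3}$$

**Theorem 5.1.** *Let $q:W\to V$ be a Peter–Weyl map, where $W$ is a connected $n$-manifold and $H_c^n(V)\ne0$. Then $W$ is orientable, and there is an integer $d\ge1$ such that:*

*(a) every fibre has at most $d$ points, and $q$ is a $d$-sheeted covering over a dense open subset of $V$;*

*(b) $q^*H_c^n(V;\mathbb Z)\subset d\,H_c^n(W;\mathbb Z)$.*

*Proof.* By (3), $W$ is orientable and $H_c^n(V)$ is one-dimensional. Orient $W$ and put $\int_V=\int_W\circ\,q^*$. Then
$$\int_V\circ\,E_*=\int_W.\tag{4}$$
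Applying $E_*$ to classes supported in $q^{-1}(V')$ shows that
$$H_c^n(V')\to H_c^n(V)\quad\text{is onto for every nonempty open }V'\subset V.\tag{5}$$

To prove (a), we may multiply $W$ and $V$ by a Euclidean space. So in Steps 1–4 we assume $n=2m+1$ with $m\ge2$ even.

**Step 1. The signature of a cut.** Fix an orthogonal summand $\mathcal F\subset\mathcal H$. Consider the following data:

- an open set $N\subset V$;
- a continuous function $t:N\to\mathbb R$ with compact zero set $K$;
- a real local system $L$ of finite rank on $N$, with a nondegenerate symmetric form.

The sheaf $\mathcal G=\mathcal F\otimes L$ has a symmetric pairing into $\mathbb R_N$. Write $a\cdot b$ for the cup product followed by this pairing. By (4), when $\mathcal F=\mathcal H$ the pairing $\int_Va\cdot b$ is the Poincaré pairing of $q^{-1}(N)$ with coefficients $q^*L$. Passing to an orthogonal summand gives:
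$$c\in H_c^{m+1}(N;\mathcal G)\text{ is zero if }\int_Vc\cdot b=0\text{ for all }b\in H^m(N;\mathcal G).\tag{6}$$

Let $N_\pm=\{\pm t\ge0\}$. This closed cover has the Mayer–Vietoris sequence
$$H_c^m(N_+;\mathcal G)\oplus H_c^m(N_-;\mathcal G)\to H^m(K;\mathcal G)\xrightarrow{\ \partial\ }H_c^{m+1}(N;\mathcal G).$$
Using the corresponding map $\partial$ for constant coefficients, define a symmetric form on $H^m(K;\mathcal G)$ by
$$\beta(a,b)=\int_V\partial(a\cdot b).$$
It is unchanged when $N$ shrinks around $K$.

Let $I_\pm$ and $P$ be the images in $H^m(K;\mathcal G)$ of $H_c^m(N_\pm;\mathcal G)$ and $H^m(N;\mathcal G)$, respectively. The space $P$ is finite-dimensional, since it is a summand of the image of $H^m(q^{-1}N;q^*L)\to H^m(q^{-1}K;q^*L)$. Define the *signature of the cut* to be $\operatorname{sign}(\beta|_P)$.

*Claim: this number is unchanged if $N$ is replaced by a smaller open neighbourhood $N'$ of $K$.*

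Each $I_\pm$ is isotropic, because the product of two of its elements extends with compact support over $N_\pm$ and is therefore killed by $\partial$. For $b\in H^m(N;\mathcal G)$ we have $\beta(a,b|_K)=\int_V\partial a\cdot b$. So (6) gives
$$P^\perp=\ker\partial=I_++I_-.$$

Let $P'\supset P$ be the space defined by $N'$, and let $P'_\pm\supset I_\pm$ be the image of $H^m(N'_\pm;\mathcal G)$. Mayer–Vietoris without supports gives $P'=P'_+\cap P'_-$. Suppose $a=a_++a_-\in P'$ with $a_\pm\in I_\pm$. Then $a_+\in P'_+$ and $a_+=a-a_-\in P'_-$. So $a_+\in P'$, and likewise $a_-\in P'$. Hence
$$P^\perp\cap P'=(I_+\cap P')+(I_-\cap P').$$
A sum of two isotropic subspaces has signature zero. For any subspace $P$ of a finite-dimensional space $P'$ with a symmetric form, degenerate or not,
$$\operatorname{sign}P'=\operatorname{sign}P+\operatorname{sign}(P^\perp\cap P').$$
This proves the claim.

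For classes $a,b$ on $N$ we have $\beta(a|_K,b|_K)=\int_V\partial(1)\smile(a\cdot b)$. So, for fixed $N$ and $L$, the signature depends on $t$ only through $\partial(1)\in H_c^1(N)$. For any compact $C\supset K$ in $N$, this class is, up to a universal sign, the image of the indicator function of $\{t>0\}$ under $H^0(N\setminus C)\to H^1_c(N)$. Thus the signature depends on $t$ only through its sign outside a compact subset of $N$.

**Step 2. Test maps.** There is a closed oriented surface $S$ with a real symplectic local system $L_1$ such that the symmetric form on $H^1(S;L_1)$ has nonzero signature. For example, take the first cohomology of the fibres of a surface bundle over $S$ with nonzero signature [A, M].

Put $\Sigma=S\times\dots\times S$, with $m$ factors, and $L_\Sigma=L_1^{\boxtimes m}$. As $m$ is even, $L_\Sigma$ has a nondegenerate symmetric form. By the Künneth formula,
$$s:=\operatorname{sign}H^m(\Sigma;L_\Sigma)\ne0.$$
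Since $S\times\mathbb R$ embeds as an open subset of $\mathbb R^3$, induction on the number of factors gives an open embedding
$$\Sigma\times\mathbb R\subset\mathbb R^n\subset\mathbb S^n=\mathbb R^n\cup\{\infty\}.$$

Let $V^+$ be the one-point compactification, with an isolated point added if $V$ is compact. For a pointed map $g:V^+\to\mathbb S^n$, put $N=g^{-1}(\Sigma\times\mathbb R)$ and pull back $L_\Sigma$ and the real coordinate. Denote the signature of this cut by $\sigma(\mathcal F,g)$.

This number is invariant under pointed homotopy. It suffices to compare $g$ with a uniformly close map $g'$. By Step 1 we may compute both signatures on $g^{-1}(\Sigma\times(-1,1))$. There the two maps to $\Sigma$ are close, so the local systems are isometrically isomorphic. The two real coordinates have the same nonzero sign outside the compact set $g^{-1}(\Sigma\times[-\frac12,\frac12])$. So the signatures agree.

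If $\phi_e$ is a pointed self-map of $\mathbb S^n$ of degree $e\ge1$, then
$$\sigma(\mathcal F,\phi_eg)=e\,\sigma(\mathcal F,g).\tag{7}$$
Indeed, we may take $\phi_e$ to map $e$ disjoint open balls onto $\mathbb R^n$ by orientation-preserving homeomorphisms, and everything else to $\infty$. The cut is then a disjoint union of $e$ cuts, each belonging to a map homotopic to $g$.

**Step 3. The signature is proportional to the degree.** Let $u$ be the orientation class of $\mathbb S^n$ and put $\deg g=\int_Vg^*u\in\mathbb Z$.

Since $n$ is odd, Serre's finiteness theorem [S] implies that the mapping telescope of $\phi_1,\phi_2,\phi_3,\dots$ is a $K(\mathbb Q,n)$. This space represents rational Čech cohomology on compact metrizable spaces [Hu], and maps and homotopies from a compact space land in a finite part of the telescope. We obtain two facts.

- For open $V'\subset V$, every class in $H_c^n(V';\mathbb Q)$ has a positive multiple of the form $g^*u$, with $g:V'^+\to\mathbb S^n$ pointed.
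- If $g_1^*u=g_2^*u$ in $H^n_c(V;\mathbb Q)$, then $\phi_eg_1\simeq\phi_eg_2$ for some $e\ge1$.

By the first fact and (5), for every nonempty open $V'\subset V$ there is a map of positive degree that equals $\infty$ outside $V'$.

If $g_1,g_2$ have positive degrees $e_1,e_2$, then $\phi_{e_2}g_1$ and $\phi_{e_1}g_2$ have the same rational class. By the second fact and (7), the number
$$\lambda(\mathcal F)=\frac{\sigma(\mathcal F,g)}{\deg g}$$
is the same for all $g$ of positive degree.

By (4), $\sigma(\mathcal H,g)$ equals the signature attached to $gq$ and the constant sheaf on $W$. Everything above applies to the Peter–Weyl map $\mathrm{id}_W$. We can therefore compute $\lambda(\mathcal H)$ using the degree-one map $W^+\to\mathbb S^n$ that collapses the complement of a chart. Its cut is $\Sigma\times\mathbb R$, so
$$\lambda(\mathcal H)=\pm s\ne0.\tag{8}$$

**Step 4. Proof of (a).** Let $\mathcal F$ be an orthogonal summand with finite-dimensional stalks. Inner products of local sections are locally constant, so an orthonormal basis of a stalk extends to orthonormal sections nearby. The rank of $\mathcal F$ is therefore lower semicontinuous. By Baire's theorem, it is locally constant on a dense open set.

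Near a point of that set, $\mathcal F$ is isometric to a constant sheaf $\mathbb R^\rho$ with its standard inner product. Choosing $g$ equal to $\infty$ outside such a neighbourhood gives
$$\lambda(\mathcal F)=\rho\,\lambda(\mathbb R_V).\tag{9}$$

Now fix one $g$ of positive degree. The space $P$ for $\mathcal H$ is finite-dimensional, and cohomology on the compact set $K$ commutes with directed unions. So $P\subset H^m(K;\mathcal F\otimes L)$ for all sufficiently large $\mathcal F$ in the Peter–Weyl family. As $\mathcal F$ is a summand, its own space $P$ then equals that of $\mathcal H$. Hence $\lambda(\mathcal F)=\lambda(\mathcal H)$.

By (8) and (9), $\lambda(\mathbb R_V)\ne0$, and every sufficiently large $\mathcal F$ has rank
$$d=\lambda(\mathcal H)/\lambda(\mathbb R_V)$$
on a dense open set. By semicontinuity its rank is at most $d$ everywhere. Taking the union, all fibres of $q$ have at most $d$ points, with equality on a dense set. Since $q$ is open and proper, the set where equality holds is open and $q$ is a covering over it.

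**Step 5. Proof of (b).** Return to the original dimension. Let $V_i$ be the locally closed set over which fibres have $i$ points. Over each $V_i$, the proper open map $q$ is a covering.

For $i<d$, the set $q^{-1}(V_i)$ has empty interior, because $q$ is open. A subset of an $n$-manifold with empty interior has covering dimension at most $n-1$ [HW, Ch. IV]. So $\dim V_i\le n-1$, and the exact sequences of the filtration give $H_c^n(V\setminus V_d;\mathbb Z)=0$. Hence $H_c^n(V_d;\mathbb Z)\to H_c^n(V;\mathbb Z)$ is onto.

The first group is generated by generators $a$ of $H^n_c(D;\mathbb Z)$, where $D$ runs over evenly covered open balls in the manifold $V_d$. For each sheet $D_j$ over $D$, (4) gives
$$\int_{D_j}q^*a=E(1_{D_j})\int_Va.$$
The left side is $\pm1$, and $E(1_{D_j})$ is a positive constant. So all the signs agree, and $\int_Wq^*a=\pm d$. ∎

## 6. Proof of Theorem B

Let $n=\dim M$. The case $n=0$ is trivial, so assume $n\ge1$.

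We use the real cohomological dimension $\dim_{\mathbb R}$ of locally compact metrizable spaces [B, II.16]. The condition $\dim_{\mathbb R}\le j$ means that compactly supported cohomology vanishes above degree $j$ for all sheaves of real vector spaces. It is equivalent to $H_c^{j+1}(N)=0$ for all open subsets $N$. This dimension is local, monotone on locally closed subsets, and subadditive on products.

### 6.1. Applying the finiteness theorem to slices

**Lemma 6.1.** *We have $k\le n$ on $p(M)$. The locally closed set $Y_j=\{y\in p(M):k(y)=j\}$ satisfies $\dim_{\mathbb R}Y_j\le n-j$.*

*Proof.* Let $O$ be the orbit of $x\in M$, and let $Z_1$ be a model that is an equivariant image of $O$. Refining does not lower dimension. So by Lemma 4.2 we may assume that some closed disc $D\subset Z_1$ of full dimension has its preimage in $M$. Write $O$ as the inverse limit of a sequence of models starting with $Z_1$. The bonding maps are fibre bundles, so $D$ lifts successively to all of them. This embeds $D$ in $M$, whence $\dim Z_1\le n$.

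If $p(x)\in Y_j$, choose a slice at $x$ with $\dim Z=j$. After refining, $q^{-1}(N_0\times D)\subset M$ for an open neighbourhood $N_0$ of $p(x)$ and an open $j$-disc $D\subset Z$. For relatively open $N\subset N_0\cap Y_j$, Proposition 4.3 and (3) give
$$H_c^i(N)\cong H_c^{i+j}(N\times D)\hookrightarrow H_c^{i+j}\big(q^{-1}(N\times D)\big).$$
The last group vanishes for $i+j>n$. ∎

**Lemma 6.2.** *Let $r:T\to Z$ be a slice. Let $V\subset p(T)\times Z$ be connected and open, with $q^{-1}(V)\subset M$ and $H_c^n(V)\ne0$. Then for every component $W$ of $q^{-1}(V)$, the map $q:W\to V$ is a Peter–Weyl map. In particular, Theorem 5.1 applies to it.*

*Proof.* The set $W$ is open and closed in $q^{-1}(V)$. Since $q$ is open and proper, $q(W)=V$.

Let $V^0\subset V$ be the closed subset where $k=\dim Z$. Its complement has a finite filtration with strata $V\cap(Y_j\times Z)$, $j>\dim Z$. By Lemma 6.1, each stratum has real cohomological dimension less than $n$. So $H_c^n(V\setminus V^0)=0$, and therefore $H_c^n(V^0)\ne0$.

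By Proposition 4.3, the map $W^0=W\cap q^{-1}(V^0)\to V^0$ is a Peter–Weyl map. So $H_c^n(W^0)\ne0$ by (3). As $W^0$ is closed in the connected manifold $W$, it equals $W$. ∎

### 6.2. Regular points are dense

Call $x\in X$ **regular** if it lies in the domain of a slice that is injective on every orbit in that domain. The regular points form a saturated open set. By Corollary 3.3, we have the following criterion:

> If, for some slice, all fibres of $q$ over a neighbourhood of $q(x)$ are single points, then $x$ is regular.

**Lemma 6.3.** *Every nonempty open subset $M'$ of $M$ contains a regular point.*

*Proof.* Choose $x\in M'$ maximizing $k(p(x))$, and a slice at $x$ with $\dim Z=k(p(x))$. After refining, there is an open $V'\ni q(x)$ with $q^{-1}(V')\subset M'$. On $V'$ we have $k=\dim Z$, so the fibres over $V'$ are totally disconnected.

Take an open ball $D\subset q^{-1}(V')$, and let $\mathbb R_D$ be its constant sheaf extended by zero. Then
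$$H_c^n(V';q_*\mathbb R_D)=H_c^n(D)\ne0.$$
Hence $\dim_{\mathbb R}V'\ge n$, and some open $V\subset V'$ has $H_c^n(V)\ne0$. As an open image of a manifold, $V'$ is locally connected, so we may take $V$ connected.

By Lemma 6.2 and Theorem 5.1(a), $q$ is injective on some nonempty open $N\subset M'$. Apply Lemma 4.2 at a point $x'\in N$. The fibres of the refined map $q'$ over a neighbourhood of $q'(x')$ lie in $N$, and each lies in a fibre of $q$. So they are single points, and $x'$ is regular. ∎

### 6.3. There is only one regular type

Say that two regular points have the same **type** if some equivariant homeomorphism between their orbits carries the connected component of the first point to that of the second. A slice that is injective on orbits identifies each of these orbits with its model. So type is locally constant on the regular set.

Fix a regular point of $M$. Identify its orbit with a model $Z_*$, and its component with $K_*\subset Z_*$. Let $U$ be the open set of regular points of $M$ of this type.

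**Proposition 6.4.** *$U$ is dense in $M$.*

*Proof.* Suppose not. Let $C$ be the closure of $U$ in $M$, and let $B$ be the boundary of $C$ in $M$. Since $M$ is connected, $B$ is nonempty. It contains no regular point, because type is locally constant. Every neighbourhood of a point of $B$ meets both $U$ and $M\setminus C$.

*Step 1: there is a slice $r:T\to Z$ with $T\cap B\ne\emptyset$ that is injective on every orbit meeting $T\cap B$.*

Let $\mathcal Z$ be the class of models that are equivariant images of orbits meeting $B$. Each such map extends to a slice, whose domain meets $U$. So every member of $\mathcal Z$ is an equivariant image of $Z_*$.

We claim that there is no infinite tower $Z_1\leftarrow Z_2\leftarrow\cdots$ of non-injective equivariant maps in $\mathcal Z$. The dimensions in such a tower are at most $\dim Z_*$. After discarding finitely many terms, all the maps are therefore coverings of degree at least two. The fibres of the composites
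$$s_i:Z_*\to Z_i\to Z_1$$
then have at least $2^{i-1}$ components.

On the other hand, the $s_i$ form a bounded sequence in the finite-dimensional space of $v$-equivariant maps on $Z_*$, where $v$ is the corepresentation of $Z_1$. These maps are smooth by Proposition 3.2. So a subsequence converges in $C^1$ to an equivariant map $s:Z_*\to Z_1$, which is a submersion. By stability of regular level sets on a compact manifold, the fibres of these $s_i$ over a fixed point are eventually diffeomorphic to that of $s$. This contradiction proves the claim.

Hence there is $Z\in\mathcal Z$ such that every equivariant map to $Z$ from a member of $\mathcal Z$ is injective. Extend the map from the corresponding orbit to a slice $r:T\to Z$. If $r$ identified two points of an orbit $O$ meeting $B$, we could separate them by an equivariant $\varphi$. Then $(r,\varphi)(O)\to Z$ would not be injective, contrary to the choice of $Z$.

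*Step 2: the structure of $q$ near $B$.*

By Step 1, $q^{-1}(q(b))=\{b\}$ for all $b\in B\cap T$. Fix $w\in B\cap T$. Since $q$ is proper and open, there is a connected open $V\ni q(w)$ such that $W=q^{-1}(V)$ lies in a chart of $M$. Each component of $W$ maps onto $V$, and so contains $w$. Thus $W$ is a connected orientable manifold.

Put $B_W=B\cap W$. Then $q$ maps $B_W$ homeomorphically onto a closed subset of $V$, and $q^{-1}(q(B_W))=B_W$. The set $W\setminus B_W$ is the disjoint union of the nonempty open sets $W\cap\operatorname{int}C$ and $W\setminus C$.

Let $V_1$ be a component of $V\setminus q(B_W)$. Let $W'$ be a nonempty union of components of $q^{-1}(V_1)$, and assume $W'\ne W\setminus B_W$. Then $W'\cup B_W$ is a proper closed subset of $W$, so its $H^n_c$ vanishes. Consequently the connecting map
$$H_c^{n-1}(B_W;\mathbb Z)\to H_c^n(W';\mathbb Z)$$
is onto. Use naturality for the proper map $W'\cup B_W\to V_1\cup q(B_W)$, which is a homeomorphism on $B_W$. It follows that
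$$q^*:H_c^n(V_1;\mathbb Z)\to H_c^n(W';\mathbb Z)\quad\text{is onto.}\tag{10}$$

First take $W'$ to be a single component. This is allowed because $W\setminus B_W$ is disconnected. The target in (10) is then $\mathbb Z$, so $H_c^n(V_1)\ne0$ and Lemma 6.2 applies. Theorem 5.1(b) and (10) force $d=1$. So every component of $W\setminus B_W$ maps homeomorphically onto a component of $V\setminus q(B_W)$.

Since $w$ is not regular, $q$ is not injective on $W$. So two distinct components $W_1,W_2$ have the same image $V_1$. If there were any further component, (10) for $W'=W_1\cup W_2$ would give a surjection $\mathbb Z\to\mathbb Z^2$. Hence, after renumbering,
$$W_1=W\cap\operatorname{int}C,\qquad W_2=W\setminus C.$$

*Step 3: the contradiction.*

Take $u\in U\cap W$. Its $q$-fibre is $\{u,u'\}$, with $u'\in W\setminus C$. The orbit $O$ of $u$ is isomorphic to the model $Z_*$, so $r:O\to Z$ is a double covering by Proposition 3.2. Its deck involution $\tau$ satisfies
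$$f\circ\tau=2\,\mathrm{Av}(f)\circ r-f,$$
where $\mathrm{Av}$ denotes fibre averaging. By Proposition 3.2, $\tau$ is equivariant. Thus $u'=\tau(u)$ is a regular point of $M$ of the same type as $u$. So $u'\in U\subset C$, a contradiction. ∎

### 6.4. Conclusion

For $u\in U$, an equivariant homeomorphism of its orbit onto $Z_*$ sends $u$ to a point $z\in K_*$. Hence
$$\alpha_u(C(X))=\alpha_z(C(Z_*))\subset Q_{K_*},$$
and $Q_{K_*}$ is commutative by Proposition 3.1. By Proposition 6.4 and norm continuity, $\alpha_x(C(X))\subset Q_{K_*}$ for all $x\in\overline M$. As noted in Section 2, the resulting commutation relations hold in the original quantum group for $f\in A$, and then for all $f$ by density.

If $M$ is dense and the action is faithful, the original $Q$ is therefore $C(G)$ for a compact group $G$, and the replacement made in Section 2 did not change it. Moreover $Q=Q_{K_*}$, so $Q$ is generated by the entries of the single orthogonal corepresentation defining $Z_*$. This is a faithful finite-dimensional representation of $G$, so $G$ is a Lie group. This proves Theorem B, and hence Theorem A. ∎
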